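\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\pd}{\mathcal P_d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bv}{\mathbf v}
\newcommand{\bu}{\mathbf u}
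\newcommand{\p}{\mathbf p}
\newcommand{\q}{\mathbf q}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sh}{\mathsf h}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{o_{\PP}(1)}
\newcommand{\Wisv}{\mathrm{Wishart}^{-1}}
\newcommand{\IW}{\mathrm{IW}}
\DeclareMathOperator{\Bart}{Bart}
\DeclareMathOperator{\tr}{tr}

\title[Free energy and fluctuations of inverse-Wishart polymers]{Stationary measures, free energy and Airy fluctuations of inverse-Wishart polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inverse-Wishart polymer is a $d\times d$ matrix version of the log-gamma polymer, defined for $\theta>\frac{d-1}{4}$. Barraquand and Ouyang found a one-parameter family of stationary measures for $\theta>\frac{d-1}{2}$, and conjectured a law of large numbers with an unknown limit. We construct a $d$-parameter family of stationary measures for every $\theta>\frac{d-1}4$. We prove the conjecture and identify the limit as $-2d\,\psi(\theta-\frac{d-1}{4})$. We then determine the fluctuations: the logarithms of the $d$ eigenvalues of the partition function converge, under KPZ scaling, to the top $d$ curves of the Airy line ensemble. We also prove the law of large numbers conjectured for the model on a strip.
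\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Preface}
The asymptotics of the log-gamma polymer are well understood. Sepp\"al\"ainen \cite{Sep12} obtained the free energy and the fluctuation exponents from its stationary measures. Exact formulas \cite{COSZ14} led to a Tracy--Widom limit \cite{BCR13}, and Zhang \cite{Zha25} proved convergence to the directed landscape of \cite{DOV22}.

\medskip
Arista, Bisi and O'Connell \cite{ABO23} replaced the inverse-gamma weights by $d\times d$ inverse-Wishart matrices. Stationary measures for this model were predicted by Krajenbrink and Le Doussal \cite{KLD24} and established by Barraquand and Ouyang \cite{BO25}. They require $\theta>\frac{d-1}2$, although the model makes sense for $\theta>\frac{d-1}4$. Moreover, the value of the free energy that they suggest is wrong, as shown in \cite{BO25} for $d\geq3$ by means of an annealed upper bound. The existence of the free energy was left there as a conjecture. We are not aware of later progress on these questions.

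\medskip
In this paper we find stationary measures in the whole range of $\theta$, compute the free energy, and identify the joint scaling limit of all the eigenvalues.

The main obstacle is that the recurrence is not linear, so that there is no sum over paths. We get around it by writing the partition function, in law, as the Gram matrix of the solution of a linear recurrence in spaces of very large dimension. The squared norm of a single vector then evolves as a log-gamma polymer, and the product of the $k$ largest eigenvalues is governed by the $k$-th exterior power of the recurrence. We show that this exterior power behaves like the partition function of $k$ disjoint paths. The lower bound comes from an anti-concentration inequality, and the matching upper bound on the fluctuation scale comes from the new stationary measures.

\subsection{Stationary measures on $\ZZ_{\geq0}^2$}
\subsubsection{Notations and the model}
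Let $\pd$ be the cone of real positive definite $d\times d$ matrices. The measure $d\mu(x)=(\det x)^{-\frac{d+1}2}\prod_{i\leq j}dx_{ij}$ is invariant under inversion and under the congruences $x\mapsto G^\top xG$, $G\in\mathrm{GL}_d$. For $\gamma>\frac{d-1}2$, the law $\Wisv(\gamma)$ has density $\Gamma_d(\gamma)^{-1}(\det x)^{-\gamma}e^{-\tr x^{-1}}$ with respect to $\mu$. We write $x\star y=y^{1/2}xy^{1/2}$. The digamma function is $\psi$, and $\psi_d(\gamma)=\sum_{k=1}^d\psi(\gamma-\frac{k-1}2)$. Throughout, $d\geq1$, $\theta>\frac{d-1}4$, and
\[
\vt:=\theta-\frac{d-1}{4}>0 .
\]

\begin{definition}[Inverse-Wishart polymer]
Let $(W(n,m))_{n,m\geq1}$ be independent with law $\Wisv(2\theta)$. Given positive semidefinite boundary values $Z(n,0)$, $Z(0,m)$ independent of $W$, set
\begin{equation}\label{eq:rec}
Z(n,m)=W(n,m)\star\big(Z(n-1,m)+Z(n,m-1)\big),\qquad n,m\geq1 .
\end{equation}
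The \emph{delta boundary condition} is $Z(1,0)=\id$, with all other boundary values equal to zero.
\end{definition}

\subsubsection{Stationarity result}
Let $\mathcal T_d$ be the group of upper triangular matrices with positive diagonal. When $Z(\p)\in\pd$, write $Z(\p)=T(\p)^\top T(\p)$ with $T(\p)\in\mathcal T_d$. If $\q-\p\in\{(1,0),(0,1)\}$, the \emph{increment} on the edge $\{\p,\q\}$ is $T(\p)T(\q)^{-1}$.

For $\rho\in(0,\infty)^d$, the Bartlett law $\Bart(\rho)$ is the law of a matrix $V\in\mathcal T_d$ with independent entries, where $V_{kk}^2$ is gamma distributed with shape $\rho_k$ and $V_{ij}\sim\mathcal N(0,\frac12)$ for $i<j$.

\begin{theorem}\label{thm:stat}
Let $\bu\in(-\vt,\vt)^d$ and write $\vt\pm\bu=(\vt\pm u_k)_{k\leq d}$. Suppose that the increments on the two axes are independent, with law $\Bart(\vt-\bu)$ on horizontal edges and $\Bart(\vt+\bu)$ on vertical edges. Then the same is true along every down-right path in $\ZZ^2_{\geq0}$. In particular, for all $n,m\geq0$,
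\begin{equation}\label{eq:mean}
\EE\log\frac{\det Z(n,m)}{\det Z(0,0)}=-\sum_{k=1}^d\big(n\psi(\vt-u_k)+m\psi(\vt+u_k)\big).
\end{equation}
If $T(0,0)$ is distributed according to the left Haar measure of $\mathcal T_d$, independently of the boundary increments, then the $\sigma$-finite law of $\big(Z(l+n,l),Z(l,l+m)\big)_{n,m\geq0}$ is the same for all $l\geq0$.
\end{theorem}

Theorem \ref{thm:stat} is proven in Section \ref{sec:stat}. Its last assertion is stationarity in the sense of \cite[Theorem 1.10]{BO25}, where the reference matrix has law $\mu$ instead.

\begin{remark}\label{rem:line}
The Wishart and inverse-Wishart walks of \cite[Proposition 1.6]{BO25} correspond to the line $u_k=u+\frac{d+1-2k}4$, $u\in\RR$. This line meets the cube $(-\vt,\vt)^d$ only if $\theta>\frac{d-1}2$. For $d\geq2$ it misses the point $\bu=0$, which is the one that governs the diagonal direction.
\end{remark}

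\subsection{Law of large numbers}
Let $\lambda_1(n,m)\geq\dots\geq\lambda_d(n,m)$ be the eigenvalues of $Z(n,m)$ under the delta boundary condition. The shape function of the log-gamma polymer with parameter $2\vt$ is
\[
g(s,t)=\min_{|u|<\vt}\big(-s\psi(\vt-u)-t\psi(\vt+u)\big),\qquad s,t>0 .
\]

\begin{theorem}\label{thm:lln}
For every $\delta\in(0,1)$ there are $C,c>0$, depending on $d,\theta,\delta$, such that for $\delta\leq n/m\leq\delta^{-1}$, $1\leq k\leq d$ and $\kappa\geq0$,
\begin{equation}\label{eq:tail}
\PP\Big(\big|\log\lambda_k(n,m)-g(n,m)\big|>\kappa m^{1/3}\Big)\leq Ce^{-c\kappa}.
\end{equation}
Hence $N^{-1}\log\lambda_k(\lfloor sN\rfloor,\lfloor tN\rfloor)\to g(s,t)$ almost surely for all $s,t>0$, and
\begin{equation}\label{eq:lln}
\frac{\log\det Z(N,N)}{N}\xrightarrow{N\to\infty}f_d^\theta:=-2d\,\psi\Big(\theta-\frac{d-1}4\Big)\qquad\text{a.s.}
\end{equation}
\end{theorem}

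Theorem \ref{thm:lln} is proven in Section \ref{sec:lln}, and \eqref{eq:lln} settles \cite[Conjecture 1.13]{BO25}. By strict concavity of $\psi$, we have $f_d^\theta<-2\psi_d(\theta)$ when $d\geq2$ and $\theta>\frac{d-1}2$, in agreement with the simulations reported there. Since $\psi(x)>\log(x-\frac12)$, the limit also lies strictly below the upper bound $-2d\log(\theta-\frac{d+1}4)$ of \cite{BO25}.

\subsection{Fluctuations}
Let $\cL(x,s;y,t)$ be the directed landscape \cite{DOV22}. The length of a continuous path $\pi:[s,t]\to\RR$ is the infimum of $\sum_j\cL(\pi(t_{j}),t_{j};\pi(t_{j+1}),t_{j+1})$ over all partitions of $[s,t]$. For weakly increasing $\bx,\by\in\RR^k$, let $\cL(\bx,s;\by,t)$ be the supremum of the total length of $k$ paths, from $(x_i,s)$ to $(y_i,t)$, that are disjoint on $(s,t)$. Write $x^k=(x,\dots,x)\in\RR^k$. By \cite{DZ21}, the relations
\begin{equation}\label{eq:airy}
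\cA_1(x)+\dots+\cA_k(x)=\cL(0^k,0;x^k,1),\qquad k\geq1,
\end{equation}
define a parabolic Airy line ensemble $\cA$. In particular $\cA_1(0)>\cA_2(0)>\cdots$ is the Airy point process, the edge limit of the GUE spectrum.

Set $a=(-\psi''(\vt))^{1/3}$ and $b=2a^2/\psi'(\vt)$, and define
\[
\mathfrak h_k^N(x,t)=\frac{\log\lambda_k(n,m)+\psi(\vt)(n+m)}{aN^{1/3}},\qquad n=\lfloor tN+bxN^{2/3}\rfloor,\quad m=\lfloor tN\rfloor .
\]

\begin{theorem}\label{thm:airy}
The processes $(\mathfrak h^N_1,\dots,\mathfrak h^N_d)$, $N\geq1$, can be coupled with $\cL$ so that, for all $t,A>0$ and $k\leq d$,
\[
\sup_{|x|\leq A}\Big|\sum_{j=1}^k\mathfrak h^N_j(x,t)-\cL(0^k,0;x^k,t)\Big|\xrightarrow{N\to\infty}0\qquad\text{in probability.}
\]
In particular, $(\mathfrak h^N_k(\cdot,1))_{k\leq d}$ converges in law to $(\cA_k)_{k\leq d}$, uniformly on compact sets, and
\[
\frac{\log\det Z(N,N)-Nf_d^\theta}{aN^{1/3}}\xrightarrow{N\to\infty}\cA_1(0)+\dots+\cA_d(0)
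\]
in law, with convergence of all moments.
\end{theorem}

Theorem \ref{thm:airy} is proven in Section \ref{sec:airy}. Unlike the other theorems, it uses results on the directed landscape, which we state in Section \ref{subsec:landscape}.

\subsection{Model on a strip}
Consider the strip $\{(n,m):0\leq m\leq n\leq m+N\}$ of width $N\geq1$. As in \cite{BO25}, let the weights be independent, with law $\Wisv(\theta+u)$ when $n=m$, $\Wisv(\theta+v)$ when $n=m+N$, and $\Wisv(2\theta)$ otherwise. Starting from data on the row $m=0$, apply \eqref{eq:rec} and omit the terms that lie outside the strip.

\begin{theorem}\label{thm:strip}
Assume that $2\theta,\ \theta+u,\ \theta+v>\frac{d-1}2$. For any initial probability law on $\pd^{N+1}$, the sequence $n^{-1}\log\det Z(n,n)$ converges almost surely to a finite constant that does not depend on this law. If $u+v=0$, the constant is $-\psi_d(\theta-u)-\psi_d(\theta+u)$.
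\end{theorem}

This proves \cite[Conjecture 1.20]{BO25}, and the existence of the limit needs no condition on $u+v$.

\subsection*{Outline of the rest of the paper}
Section \ref{sec:stat} deals with stationarity. Section \ref{sec:linear} introduces the linear model, which is applied to the law of large numbers in Section \ref{sec:lln} and to fluctuations in Section \ref{sec:airy}. Section \ref{sec:strip}, on the strip, can be read independently. Appendix \ref{app} proves a lemma about the directed landscape.

\section{Stationary measures}\label{sec:stat}

\subsection{Preliminaries}
For $x=T^\top T$ with $T\in\mathcal T_d$ and for $\alpha\in\RR^d$, put $p_\alpha(x)=\prod_kT_{kk}^{2\alpha_k}$. Then $p_\alpha(T^\top yT)=p_\alpha(y)p_\alpha(x)$ for all $y\in\pd$. The next lemma is the classical Bartlett decomposition of the Riesz laws (see \cite{HL01}). Cholesky coordinates were used for random walks on $\pd$ in \cite{ABO21}.

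\begin{lemma}\label{lem:bart}
Let $V\sim\Bart(\rho)$, $\beta_k=\rho_k+\frac{k-1}2$ and $\alpha_k=\rho_k+\frac{d-k}2$. With respect to $\mu$, the matrix $V^\top V$ has density proportional to $p_\beta(x)e^{-\tr x}$, and $(VV^\top)^{-1}$ has density proportional to $p_\alpha(x)^{-1}e^{-\tr x^{-1}}$.
\end{lemma}

\begin{proof}
In the coordinates $x=T^\top T$ we have $d\mu=2^d\prod_kT_{kk}^{-k}\prod_{i\leq j}dT_{ij}$, which gives the first claim. Reversing the order of the basis, we deduce that $VV^\top$ has density proportional to $\prod_kV_{kk}^{2\alpha_k}e^{-\tr VV^\top}$. The Cholesky factor of $(VV^\top)^{-1}$ is $V^{-1}$ and $\mu$ is invariant under inversion, which gives the second claim.
\end{proof}

For $k\geq1$, let $\IW_k$ be the $k\times k$ inverse-Wishart law with parameter $2\vt+\frac{k-1}2$. We call \emph{$k$-polymer} the recurrence \eqref{eq:rec} with weights of law $\IW_k$. The $d$-polymer is our model, and the $1$-polymer is the log-gamma polymer with parameter $2\vt$.

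By Lemma \ref{lem:bart}, $\IW_k$ is the law of $(VV^\top)^{-1}$ when $\rho_j=2\vt+\frac{j-1}2$. These parameters do not depend on $k$. Hence the upper left $k\times k$ corner of a matrix $W\sim\IW_K$ has law $\IW_k$. By orthogonal invariance,
\begin{equation}\label{eq:corner}
U^\top WU\sim\IW_k\qquad\text{for every isometry }U:\RR^k\to\RR^K .
\end{equation}

\subsection{Proof of Theorem \ref{thm:stat}}
The computation below extends the one-layer Cauchy identity of \cite{BO25} from powers of the determinant to the functions $p_\alpha$. Let
\[
\alpha_k=\vt-u_k+\tfrac{d-k}2,\qquad\beta_k=\vt+u_k+\tfrac{k-1}2,\qquad w_\alpha(x,y)=\frac{p_\alpha(x)}{p_\alpha(y)}e^{-\tr[xy^{-1}]},
\]
and define $w_\beta$ likewise. Since $\alpha_k+\beta_k=2\theta$, we have $p_\alpha p_\beta=\det^{2\theta}$.

Lemma \ref{lem:bart} has the following consequences. If the left end of a horizontal edge has a fixed value $x$, the increment has law $\Bart(\vt-\bu)$ exactly when the value at the right end has density proportional to $w_\alpha(x,\cdot)$. If the top of a vertical edge has a fixed value $x$, the increment has law $\Bart(\vt+\bu)$ exactly when the value at the bottom has density proportional to $w_\beta(\cdot,x)$. The normalizing constants do not depend on $x$.

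Consider a unit square with values $x,z,y,z'$ at its north-west, south-west, south-east and north-east corners. Given all previously computed values, $z'$ has density
\begin{equation}\label{eq:kernel}
\Gamma_d(2\theta)^{-1}\det(x+y)^{2\theta}(\det z')^{-2\theta}e^{-\tr[(x+y)z'^{-1}]} .
\end{equation}
This kernel commutes with congruences, and a congruence by an element of $\mathcal T_d$ does not change increments. So the conditional law of the north and east increments depends only on the west and south increments, and to compute it we may take $x$ deterministic.

Suppose that the west and south increments are independent with the stated laws. Then $y$ has density proportional to
\[
\int_{\pd}w_\beta(z,x)w_\alpha(z,y)\,d\mu(z)=\frac{\Gamma_d(2\theta)\det(x^{-1}+y^{-1})^{-2\theta}}{p_\beta(x)p_\alpha(y)}=\Gamma_d(2\theta)\frac{p_\alpha(x)p_\beta(y)}{\det(x+y)^{2\theta}} .
\]
Multiplying by \eqref{eq:kernel}, we find that $(z',y)$ has density proportional to $w_\alpha(x,z')w_\beta(y,z')$. Thus the north and east increments are independent with the stated laws. They are also independent of the other increments of the current down-right path, by the previous paragraph. Any finite down-right path is part of one obtained from the axes by finitely many such flips, which proves the first assertion. Formula \eqref{eq:mean} follows from $\EE\log V_{kk}^2=\psi(\rho_k)$.

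Finally, as \eqref{eq:kernel} commutes with congruences, the joint law of all the increments does not depend on the value of $T(0,0)$. We have $T(l,l)=GT(0,0)$, where $G$ is a function of the increments. By left invariance, $T(l,l)$ is Haar distributed and independent of the increments. \qed

\section{A linear model}\label{sec:linear}

\subsection{Linearization}
Let $K=K(d)\geq3d$ be the integer provided by Lemma \ref{lem:anti} below. We work in a box $\{-L,\dots,L\}^2$ that contains all the points under consideration. No constant will depend on $L$.

Define Euclidean spaces by $H_{n,m}=\RR^K$ if $n=-L$ or $m=-L$, and $H_{n,m}=H_{n-1,m}\oplus H_{n,m-1}$ otherwise. To each vertex with $n,m>-L$, attach a matrix $\mathsf W_{n,m}\sim\IW_{\dim H_{n,m}}$ and Haar distributed orthogonal transformations $O'_{n,m}$ of $H_{n-1,m}$ and $O_{n,m}$ of $H_{n,m-1}$. All of these are independent. We consider the linear recurrence
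\begin{equation}\label{eq:linear}
Y(n,m)=\mathsf W_{n,m}^{1/2}\begin{pmatrix}O'_{n,m}Y(n-1,m)\\ O_{n,m}Y(n,m-1)\end{pmatrix}
\end{equation}
for linear maps $Y(n,m):\RR^k\to H_{n,m}$. From now on, $1\leq k\leq d$.

\begin{lemma}\label{lem:gram}
Prescribe $Y$ on a row and on the part of the column $n=-L$ above that row, independently of the matrices attached to higher rows. Then the field $Z=Y^\top Y$ has the law of the $k$-polymer with the corresponding boundary values.
\end{lemma}

\begin{proof}
Condition on all previously computed values and on $O'_{n,m},O_{n,m}$. The block column in \eqref{eq:linear} has Gram matrix $S=Z(n-1,m)+Z(n,m-1)$, so it equals $US^{1/2}$ for an isometry $U$. Hence $Z(n,m)=(U^\top\mathsf W_{n,m}U)\star S$, and we conclude by \eqref{eq:corner}.
\end{proof}

\subsection{Absence of cancellations}
For nonnegative random variables, we write $X\gtrsim X'$ if
\[
\PP(X<e^{-\kappa}X')\leq Ce^{-c\kappa}\qquad\text{for all }\kappa\geq0,
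\]
with $C,c>0$ depending only on $d$. We write $X\approx X'$ if also $X'\gtrsim X$. A bounded number of such relations can be chained.

Let $\cH=\bigoplus_nH_n$ be a finite orthogonal sum. For a weakly increasing $k$-tuple $\bx$ of indices, let $\Lambda_\bx\subset\bigwedge^k\cH$ be the span of the vectors $v_1\wedge\dots\wedge v_k$ with $v_i\in H_{x_i}$. These subspaces form an orthogonal decomposition of $\bigwedge^k\cH$, and we let $P_\bx$ be the projection on $\Lambda_\bx$. If $n$ occurs $k_n$ times in $\bx$, then $\Lambda_\bx\cong\bigotimes_n\bigwedge^{k_n}H_n$.

For $Y:\RR^k\to\cH$, put $\langle Y\rangle=Ye_1\wedge\dots\wedge Ye_k$, so that $\|\langle Y\rangle\|^2=\det Y^\top Y$. Vectors of this form are called decomposable.

The next lemma is in the spirit of the Carbery--Wright inequality \cite{CW01}. The interpolation along circles in its proof is adapted from the Gaussian setting, where it is used for instance in \cite{Kan11}.

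\begin{lemma}\label{lem:anti}
There is $K=K(d)\geq 3d$ with the following property. Suppose that $\dim H_n\geq K$ for all $n$, and let $\mathbf O=\bigoplus_nO_n$ with independent Haar distributed $O_n$. For every decomposable $\phi\in\bigwedge^k\cH$ and every linear map $\Xi$ from $\bigwedge^k\cH$ to a Euclidean space,
\begin{equation}\label{eq:anti}
\big\|\Xi(\wedge^k\mathbf O)\phi\big\|^2\approx\sum_\bx\|P_\bx\phi\|^2\,\frac{\|\Xi P_\bx\|_{\mathrm{HS}}^2}{\dim\Lambda_\bx}.
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ denote the right-hand side.

\medskip\noindent\textbf{Step 1: The mean.}
Expand $(\wedge^k\mathbf O)\phi$ in the basis of wedge products of coordinate vectors. Invariance under sign changes of coordinates shows that distinct coefficients are orthogonal in $L^2$. Invariance under permutations of the coordinates of each $H_n$ shows that all coefficients in $\Lambda_\bx$ have the same second moment. Therefore the left-hand side of \eqref{eq:anti} has mean $M$, even if $\phi$ is not decomposable. Markov's inequality gives one half of \eqref{eq:anti}. For the other half we may assume that $M>0$.

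\medskip\noindent\textbf{Step 2: A lower bound with positive probability.}
Write $\phi=\langle(U_n^0S_n)_n\rangle$, with isometries $U_n^0:\RR^k\to H_n$ and $k\times k$ matrices $S_n$. The isometries $U_n=O_nU_n^0$ are independent and uniformly distributed, and
\[
\Xi(\wedge^k\mathbf O)\phi=\Phi(U):=\Xi\big\langle(U_nS_n)_n\big\rangle
\]
is a polynomial of degree $k$ in $U=(U_n)_n$.

Let $G_n=U_nR_n$ be the polar decomposition of a matrix with independent $\mathcal N(0,1/\dim H_n)$ entries. The matrices $R_n$ are independent of $U$. As $K\to\infty$, $\|R_n-\id\|$ tends to zero in every $L^p$, uniformly in $n$. We have $\Phi(G)=\Xi(\wedge^k\mathbf O)(\wedge^k\mathbf R)\phi$, where $\mathbf R$ acts as $U_n^0R_nU_n^{0\top}$ on the range of each $U_n^0$ and as the identity on the orthogonal complement of these ranges. The operator $\wedge^k\mathbf R-\id$ preserves $\Lambda_\bx$, where its norm is at most $\prod_{i\leq k}(1+\|R_{x_i}-\id\|)-1$. Applying Step 1 conditionally on $\mathbf R$, we get
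\[
\EE\|\Phi(G)-\Phi(U)\|^2\leq\eta M,
\]
where $\eta=\eta(K,d)$ tends to zero as $K\to\infty$.

Gaussian hypercontractivity gives $\EE\|\Phi(G)\|^4\leq9^k(\EE\|\Phi(G)\|^2)^2$. By the Paley--Zygmund inequality, $\|\Phi(G)\|^2$ exceeds half its mean with probability at least $9^{-k}/4$. Hence, for $K$ large enough,
\begin{equation}\label{eq:pz}
\PP\big(\|\Phi(U)\|^2\geq M/4\big)\geq9^{-k}/8 .
\end{equation}

\medskip\noindent\textbf{Step 3: Small values.}
If $p$ is a vector-valued trigonometric polynomial of degree at most $k$, the set of angles where $\|p\|<\ep\max\|p\|$ has measure at most $C\ep^{1/(2k)}$. To see this, project $p$ on the direction of its largest value and factor the result into at most $2k$ terms $e^{i\varphi}-\rho e^{i\varphi_0}$. The modulus of each term lies between $(1+\rho)|\sin\frac{\varphi-\varphi_0}2|$ and $1+\rho$.

Let $U'$ be an independent copy of $U$. Given $U$ and $U'$, choose the $U_n''$ independently and uniformly among the isometries whose range is orthogonal to those of $U_n$ and $U_n'$. This is possible since $K\geq3k$. By orthogonal invariance, $(U_n,U_n'')$ is a uniform orthonormal $2k$-frame. So the trigonometric polynomial $p(\varphi)=\Phi(U\cos\varphi+U''\sin\varphi)$ is a stationary process, and
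\[
\PP\big(\|\Phi(U)\|<\ep\|\Phi(U'')\|\big)=\frac1{2\pi}\int_0^{2\pi}\PP\big(\|p(\varphi)\|<\ep\|p(\varphi+\tfrac\pi2)\|\big)\,d\varphi\leq C\ep^{1/(2k)} .
\]
The pair $(U'',U')$ has the same law as $(U,U'')$. It follows that $\PP(\|\Phi(U)\|<\ep^2\|\Phi(U')\|)\leq2C\ep^{1/(2k)}$. Since $U'$ is independent of $U$ and satisfies \eqref{eq:pz}, we obtain $\PP(\|\Phi(U)\|^2<\ep^4M/4)\leq C'\ep^{1/(2k)}$.
\end{proof}

\subsection{Multi-path partition functions}
Let $\cH_m=\bigoplus_{n>-L}H_{n,m}$. With zero data on the column $n=-L$, the recurrence \eqref{eq:linear} defines linear maps $\sQ_{m,m'}:\cH_m\to\cH_{m'}$ for $m<m'$. They satisfy $\sQ_{m,m''}=\sQ_{m',m''}\sQ_{m,m'}$, and $\sQ_{m,m'}$ depends only on the rows $m+1,\dots,m'$.

\begin{definition}
For weakly increasing $k$-tuples of integers $\bx,\by$, let
\[
\tau(\bx,m;\by,m')=\frac{\|P_\by(\wedge^k\sQ_{m,m'})P_\bx\|^2_{\mathrm{HS}}}{\dim\Lambda_\bx}.
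\]
\end{definition}

We realize the delta boundary condition by taking for $Y(1,0)$ a fixed isometry $\RR^d\to H_{1,0}$, with zero data elsewhere on row $0$ and on the left column. This couples the eigenvalues $\lambda_k(n,m)$ with $\tau$. A tuple is called \emph{strict} if it is strictly increasing.

\begin{proposition}\label{prop:tau}
The following hold for $m<m'<m''$.
\begin{enumerate}
\item[(a)] If $\phi\in\bigwedge^k\cH_m$ is decomposable and independent of the rows above $m$, then
\[
\|P_\by(\wedge^k\sQ_{m,m'})\phi\|^2\approx\sum_\bx\|P_\bx\phi\|^2\,\tau(\bx,m;\by,m').
\]
\item[(b)] $\tau(\bx,m;\by,m'')\gtrsim\tau(\bx,m;\bz,m')\,\tau(\bz,m';\by,m'')$.
\item[(c)] If $\bx,\by$ are strict and $\tau_{ij}=\tau(x_i,m;y_j,m')$, then, summing over permutations $\sigma$,
\[
\tau(\bx,m;\by,m')^{1/2}\geq\prod_i\tau_{ii}^{1/2}-\sum_{\sigma\neq\id}\prod_i\tau_{i\sigma(i)}^{1/2}.
\]
\item[(d)] If $x_k\leq y_1$, then for $\kappa\geq0$ and constants depending on $d,\theta$,
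\[
\PP\big(\log\tau(\bx,m;\by,m')<-C(y_k-x_1+m'-m)-\kappa\big)\leq Ce^{-c\kappa}.
\]
\item[(e)] For $n,m\geq1$, we have $\lambda_1(n,m)\cdots\lambda_k(n,m)\approx\tau(1^k,0;n^k,m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We have $\sQ_{m,m'}=\sQ'\mathbf O$, where $\mathbf O=\bigoplus_nO_{n,m+1}$ is independent of $(\sQ',\phi)$. Replacing $\sQ_{m,m'}$ by $\sQ'$ does not change $\tau$. Apply Lemma \ref{lem:anti} conditionally on $(\sQ',\phi)$.

(b) Let $\phi\in\Lambda_\bx$ be a fixed decomposable unit vector. Then $\phi'=(\wedge^k\sQ_{m,m'})\phi$ is decomposable, and three applications of (a) give
\begin{align*}
\tau(\bx,m;\by,m'')\approx\|P_\by(\wedge^k\sQ_{m',m''})\phi'\|^2&\gtrsim\|P_\bz\phi'\|^2\,\tau(\bz,m';\by,m'')\\
&\approx\tau(\bx,m;\bz,m')\,\tau(\bz,m';\by,m'').
\end{align*}

(c) Let $\sQ^{ij}:H_{x_i,m}\to H_{y_j,m'}$ be the blocks of $\sQ_{m,m'}$. The operator $P_\by(\wedge^k\sQ_{m,m'})P_\bx$ is the signed sum over $\sigma$ of the operators $\bigotimes_i\sQ^{i\sigma(i)}$, each followed by a permutation of the tensor factors. The Hilbert--Schmidt norm is multiplicative on tensor products, so the claim is the triangle inequality.

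(d) Start \eqref{eq:linear} from an isometry $Y:\RR^k\to\cH_m$ with $Ye_i\in H_{x_i,m}$, and let $\phi'=P_\by(\wedge^k\sQ_{m,m'})\langle Y\rangle$. By (a), $\tau(\bx,m;\by,m')\approx\|\phi'\|^2$. If $n$ occurs $k_n$ times in $\by$, then $\phi'$ is the image under $\bigotimes_n\wedge^{k_n}Y(n,m')$ of a signed sum of distinct basis vectors of $\bigotimes_n\bigwedge^{k_n}\RR^k$. Hence $\|\phi'\|^2\geq\prod_j\lambda_{\min}(Z(y_j,m'))$.

By Lemma \ref{lem:gram}, we may estimate this product in a $k$-polymer with $\sum_nZ(n,m)=\id$. In the order of quadratic forms,
\begin{equation}\label{eq:loewner}
\lambda_{\min}(W)\,S\leq W\star S\leq\lambda_{\max}(W)\,S .
\end{equation}
For each $i,j$, fix an up-right path from $(x_i,m+1)$ to $(y_j,m')$ and multiply the numbers $\lambda_{\min}(W)$ along it. Let $\omega$ be the smallest of these $k^2$ products. Iterating \eqref{eq:loewner} gives $Z(y_j,m')\geq\omega\,\id$. Since $\EE[\lambda_{\min}(W)^{-1}]<\infty$, we have $\EE[\omega^{-1}]\leq k^2C^{y_k-x_1+m'-m}$, and Markov's inequality concludes.

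(e) By (a), each principal $k\times k$ minor of $Z(n,m)$ is $\approx\tau(1^k,0;n^k,m)$. The sum of these minors lies between $\lambda_1\cdots\lambda_k$ and $\binom dk\lambda_1\cdots\lambda_k$.
\end{proof}

\section{Law of large numbers}\label{sec:lln}

\subsection{Preliminaries}
In this section, constants depend on $d,\theta,\delta$. Let $Z^{\mathrm{LG}}$ be the $1$-polymer with delta boundary condition. The upper bounds on the right and left tails in \cite[Section 3.3.1]{BSS24} imply that, uniformly for $n/m$ in a compact subset of $(0,\infty)$ and $\kappa\geq0$,
\begin{equation}\label{eq:lg}
\PP\big(|\log Z^{\mathrm{LG}}(n,m)-g(n,m)|>\kappa m^{1/3}\big)\leq Ce^{-c\kappa}.
\end{equation}
By Lemma \ref{lem:gram} and Proposition \ref{prop:tau}(a), the same bound holds with $Z^{\mathrm{LG}}(n,m)$ replaced by $\tau(x,m_0;x+n-1,m_0+m)$, for any $x,m_0$.

The function $g$ is smooth and homogeneous of degree one. The minimizer $u(r)$ for $g(r,1)$ solves $r=\psi'(\vt+u)/\psi'(\vt-u)$, so $u'(r)<0$ and $\partial_r^2g(r,1)=\psi'(\vt-u)u'(r)<0$. Given a slope $r\in[\delta,\delta^{-1}]$, define the centered free energy
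\[
\sh(\bx,m;\by,m')=\log\tau(\bx,m;\by,m')-\sum_{i=1}^k\nabla g(r,1)\cdot(y_i-x_i,\,m'-m).
\]
The centering is additive under concatenation.

\subsection{Lower bounds for several paths}
When the endpoints are far enough apart, curvature makes the identity permutation dominate in Proposition \ref{prop:tau}(c).

\begin{lemma}\label{lem:block}
There is $\ep_0>0$ with the following property. Let $1\leq w\leq\ep_0\ell$. Suppose that consecutive entries of $\bx$, and of $\by$, differ by at least $w$, and that $|y_j-x_i-r\ell|\leq20dw$ for all $i,j$. Then
\[
\PP\big(\sh(\bx,m;\by,m+\ell)<-Cw^2/\ell\big)\leq C\exp(-cw^2/\ell^{4/3}).
\]
\end{lemma}

\begin{proof}
We may assume that $w^2/\ell^{4/3}$, and hence $w^2/\ell$, is large. Let $\gamma(z)=g(z+1,\ell)$. For $\ep_0$ small and $|z-r\ell|\leq20dw$, we have $c/\ell\leq-\gamma''(z)\leq C/\ell$ and $|\gamma(z)-\nabla g(r,1)\cdot(z,\ell)|\leq Cw^2/\ell$. Thus, for $i<i'$ and $j<j'$,
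\[
\gamma(y_j-x_i)+\gamma(y_{j'}-x_{i'})-\gamma(y_{j'}-x_i)-\gamma(y_j-x_{i'})\geq c_1w^2/\ell .
\]
Removing inversions one at a time, we see that for $\sigma\neq\id$ the sum $\sum_i\gamma(y_{\sigma(i)}-x_i)$ is smaller by at least $c_1w^2/\ell$ than its value at the identity.

By \eqref{eq:lg}, outside an event of the stated probability, each $\log\tau_{ij}$ is within $c_1w^2/(4k\ell)$ of $\gamma(y_j-x_i)$. Proposition \ref{prop:tau}(c) then gives $\tau(\bx,m;\by,m+\ell)\geq\frac14\prod_i\tau_{ii}$, and the claim follows.
\end{proof}

Next we separate $k$ paths that share an endpoint. We do so over dyadic scales, as in the construction of disjoint last passage paths in \cite{BGHH22}. For $z\in\RR$ and $w>0$, let $\bv(z,w)=(\lfloor z+iw\rfloor)_{1\leq i\leq k}$.

\begin{proposition}\label{prop:spread}
There is $\ep_1>0$ with the following property. Let $1\leq\kappa\leq\ep_1\ell^{2/3}$, $w=\kappa^{1/2}\ell^{2/3}$ and $z\in\RR$. With probability at least $1-Ce^{-c\kappa}$,
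\begin{align*}
\sh\big(x^k,m;\bv(z,w),m+\ell\big)&\geq-C\kappa\ell^{1/3}\quad\text{for all integers $x$ with }|x+r\ell-z|\leq2w,\\
\sh\big(\bv(z,w),m;y^k,m+\ell\big)&\geq-C\kappa\ell^{1/3}\quad\text{for all integers $y$ with }|y-r\ell-z|\leq2w.
\end{align*}
\end{proposition}

\begin{proof}
We prove the first bound, with $m=0$ to lighten the notation. Put $\ell_j=\lfloor2^{-j}\ell\rfloor$ and $w_j=2^{-7j/12}w$, so that
\[
\frac{w_j^2}{2^{-j}\ell}=2^{-j/6}\kappa\ell^{1/3},\qquad\frac{w_j^2}{(2^{-j}\ell)^{4/3}}=2^{j/6}\kappa .
\]
Fix a small $\ep>0$, take $\ep_1=\ep^2$, and let $J\geq0$ be the largest integer with $w_J\leq\ep2^{-J}\ell$. Then $2^{-J}\ell$ lies between $\ep^{-12/5}\kappa^{6/5}\ell^{1/5}$ and twice this number. In particular $\ell_J$ and $w_J$ are large when $\ep$ is small, and $\ell_J\leq C\kappa\ell^{1/3}$.

Given $x$, let $\bv^0=\bv(z,w)$ and $\bv^j=\bv(w_j\lfloor x/w_j\rfloor+r\ell_j,w_j)$ for $1\leq j\leq J$. All entries of $\bv^j$ are within $(k+3)w_j$ of $x+r\ell_j$. We go from $(x^k,0)$ through $(\bv^J,\ell_J),\dots,(\bv^1,\ell_1)$ to $(\bv^0,\ell)$, and account for three losses.

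First, for $\ep$ small, Lemma \ref{lem:block} applies with spacing $w_j/2$ to the step from $(\bv^{j+1},\ell_{j+1})$ to $(\bv^j,\ell_j)$. As $x$ varies, there are at most $C2^j$ such steps for each $j$. All of them satisfy $\sh\geq-C2^{-j/6}\kappa\ell^{1/3}$, except with total probability at most $C\sum_j2^j\exp(-c2^{j/6}\kappa)$.

Second, $x\leq v_1^J$ for $\ep$ small, and there are at most $C\ell$ values of $x$. By Proposition \ref{prop:tau}(d), $\sh(x^k,0;\bv^J,\ell_J)\geq-C\kappa\ell^{1/3}$ for all of them, except with probability $C\ell\exp(-c\kappa\ell^{1/3})$.

Third, we concatenate these steps by applying Proposition \ref{prop:tau}(b) $J\leq C\log\ell$ times for each $x$. Every application loses at most $\kappa\ell^{1/6}$, except with total probability $C\ell\log\ell\,\exp(-c\kappa\ell^{1/6})$.

The losses add up to at most $C\kappa\ell^{1/3}$, and the probabilities to at most $Ce^{-c\kappa}$. For the second bound, use in the same way the tuples $\bv(w_j\lfloor y/w_j\rfloor-r\ell_j,w_j)$ on the rows $\ell-\ell_j$.
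\end{proof}

\subsection{Proof of Theorem \ref{thm:lln}}
We may assume that $\kappa\geq1$. Take $r=n/m$. We claim that
\begin{equation}\label{eq:detlower}
\PP\big(\log\det Z(n,m)<d\,g(n,m)-C\kappa m^{1/3}\big)\leq Ce^{-c\kappa}.
\end{equation}
By Proposition \ref{prop:tau}(e), it suffices to bound $\sh(1^d,0;n^d,m)$ from below. Let $c_2>0$ be a small constant. If $\kappa\leq c_2m^{2/3}$, pass through the tuple $\bv(r\lfloor m/2\rfloor,\kappa^{1/2}m^{2/3})$ on row $\lfloor m/2\rfloor$, apply Proposition \ref{prop:spread} to each half, and use Proposition \ref{prop:tau}(b). If $\kappa>c_2m^{2/3}$, use Proposition \ref{prop:tau}(d). This proves \eqref{eq:detlower}.

Each diagonal entry $Z_{jj}(n,m)=\|Y(n,m)e_j\|^2$ has the law of $Z^{\mathrm{LG}}(n,m)$, by Lemma \ref{lem:gram}. Since $\lambda_1\leq\tr Z$, the estimate \eqref{eq:lg} gives the upper tail bound for $\log\lambda_1$. Since $\log\lambda_d\geq\log\det Z-(d-1)\log\lambda_1$, the estimate \eqref{eq:detlower} then gives the lower tail bound for $\log\lambda_d$. This proves \eqref{eq:tail}. The almost sure limits follow from the Borel--Cantelli lemma and $g(1,1)=-2\psi(\vt)$. \qed

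\section{Convergence to the Airy line ensemble}\label{sec:airy}

\subsection{Preliminaries}\label{subsec:landscape}
Let $\QQ^4_\uparrow=\{(x,s;y,t)\in\QQ^4:s<t\}$. We use the following known results.
\begin{enumerate}
\item[(L1)] The directed landscape has independent increments in time, and is invariant under translations and KPZ scaling. For $s<t$ in a bounded interval and all $x,y$,
\[
\Big|\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\leq\xi\log^2(2+|x|+|y|),
\]
where the random variable $\xi$ has all moments \cite[Corollary 10.7]{DOV22}.
\item[(L2)] For each $k$, the function $\cL(\bx,s;\by,t)$ is almost surely finite and continuous, including at tuples with repeated entries. These functions are jointly the scaling limit of multi-path Brownian last passage values \cite{DZ21}.
\item[(L3)] Let $\cM:\QQ^4_\uparrow\to\RR$ be a random function with independent increments in time, such that $\cM(o;p)+\cM(p;q)\leq\cM(o;q)$ whenever the times are increasing. If $\cM(p;\cdot)$ has the law of $\cL(p;\cdot)$ for every $p\in\QQ^2$, then $\cM$ has the law of $\cL$ restricted to $\QQ^4_\uparrow$ \cite[Theorem 1.1]{DZ24}.
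\item[(L4)] For $n=\lfloor tN+bxN^{2/3}\rfloor$ and $m=\lfloor tN\rfloor$, the process
\[
(x,t)\mapsto\frac{\log Z^{\mathrm{LG}}(n,m)+\psi(\vt)(n+m)}{aN^{1/3}}
\]
converges in law to $\cL(0,0;x,t)$, uniformly on compact subsets of $\RR\times(0,\infty)$. This is contained in \cite[Theorem 1.6]{Zha25}, written here in our normalization.
\item[(L5)] The processes $\tilde\cA_j(x)=\cA_j(x)+x^2$ are stationary and integrable. They satisfy $\|\tilde\cA_j(x)-\tilde\cA_j(0)\|_{L^p}\leq C_{j,p}|x|^{1/2}$ for $|x|\leq1$ and all $p<\infty$ \cite{DV21}. As $S\to\infty$, the processes $S^{1/3}(\cA_j(S^{-2/3}x)-\cA_j(0))$, $j\leq k$, converge in finite-dimensional distributions to independent two-sided Brownian motions of variance $2$ \cite[Section 1.2]{DV24}.
\end{enumerate}

In this section $r=1$, so that $\nabla g(1,1)=-\psi(\vt)(1,1)$, and $L=N^2$. Let $[x]_t=\lfloor tN+bxN^{2/3}\rfloor$ for $t\neq0$, and $[x]_0=1+\lfloor bxN^{2/3}\rfloor$. Applying this notation entrywise, define
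\[
\cM_N(\bx,s;\by,t)=\frac{\sh\big([\bx]_s,\lfloor sN\rfloor;[\by]_t,\lfloor tN\rfloor\big)}{aN^{1/3}} .
\]
We write $\op$ for a term that tends to zero in probability. By a union bound, polynomially many relations $X\gtrsim X'$ hold simultaneously in the form $\log X\geq\log X'-N^{1/6}$, with probability tending to one.

In view of Proposition \ref{prop:tau}(e), the first assertion of Theorem \ref{thm:airy} thus reduces to
\begin{equation}\label{eq:goal}
\sup_{|y|\leq A}\big|\cM_N(0^k,0;y^k,t)-\cL(0^k,0;y^k,t)\big|=\op .
\end{equation}
The other assertions then follow from \eqref{eq:airy} and \eqref{eq:tail}. We fix $k$, $t$ and $A$.

\subsection{One path}
Fix $p=(x,s)\in\QQ^2$, and start \eqref{eq:linear} from a unit vector at the vertex $([x]_s,\lfloor sN\rfloor)$. The squared norms of the solution form a log-gamma polymer, by Lemma \ref{lem:gram}. By Proposition \ref{prop:tau}(a) and (L4), $\cM_N(p;\cdot)$ converges to $\cL(p;\cdot)$ in finite-dimensional distributions.

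Hence the restrictions of $\cM_N$ to $\QQ^4_\uparrow$ are tight. Any subsequential limit has independent increments, since disjoint time intervals involve different rows. It satisfies the triangle inequality by Proposition \ref{prop:tau}(b). By (L3), it is the directed landscape.

Using Skorokhod's theorem, we now realize $\cL$ and the linear models, one for each $N$, on a common probability space, so that
\begin{equation}\label{eq:onepath}
\cM_N\to\cL\quad\text{almost surely at every point of }\QQ^4_\uparrow .
\end{equation}
This is the coupling in Theorem \ref{thm:airy}.

\subsection{The lower bound}

\begin{lemma}\label{lem:strict}
If $\bx,\by\in\QQ^k$ are strict and $s<s'$ are rational, then
\[
\cM_N(\bx,s;\by,s')\geq\cL(\bx,s;\by,s')-\op .
\]
\end{lemma}

\begin{proof}
A \emph{chain} is a finite sequence $(\bz^j,t_j)$ of strict rational tuples and increasing rational times, going from $(\bx,s)$ to $(\by,s')$. Its value is $\sum_{j}\sum_i\cL(z_i^j,t_j;z_i^{j+1},t_{j+1})$. Call it good if, for each $j$, the identity is the unique maximizer of $\sigma\mapsto\sum_i\cL(z_i^j,t_j;z_{\sigma(i)}^{j+1},t_{j+1})$.

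On the event that a given chain is good, \eqref{eq:onepath} and Proposition \ref{prop:tau}(b),(c) show that $\cM_N(\bx,s;\by,s')$ is at least its value minus $\op$. There are countably many chains. So it suffices to show that, almost surely, the supremum of the values of good chains is at least $\cL(\bx,s;\by,s')$.

Take disjoint paths $\pi_1<\dots<\pi_k$ from $(\bx,s)$ to $(\by,s')$. Their endpoints are distinct, so their mutual distances exceed some $\eta>0$. If two increasing tuples $\bz,\bz'$ have gaps at least $\eta$ and $\sigma\neq\id$, then
\[
\sum_i(z_i-z'_{\sigma(i)})^2\geq\sum_i(z_i-z_i')^2+2\eta^2 .
\]
By (L1), a chain is therefore good if its mesh is small enough and each $\bz^j$ is close enough to $\pi(t_j)$. As $\bz^j\to\pi(t_j)$, its value tends to $\sum_{j}\sum_i\cL(\pi_i(t_j),t_j;\pi_i(t_{j+1}),t_{j+1})$, which is at least the total length of the paths.
\end{proof}

\begin{proposition}\label{prop:lower}
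If $\bx=0^k$, or if $\bx\in\QQ^k$ is strict, then
\[
\inf_{|y|\leq A}\big(\cM_N(\bx,0;y^k,t)-\cL(\bx,0;y^k,t)\big)\geq-\op .
\]
\end{proposition}

\begin{proof}
Let $q$ be a large integer, let $\eta=q^{-3}$, and choose a rational $t'$ with $q^{-5}\leq t-t'\leq2q^{-5}$. For $|y|\leq A$, the tuple $\bz(y)=(\eta\lfloor y/\eta\rfloor+i\eta)_{i\leq k}$ takes at most $Cq^3$ values. For each of them, apply the second bound of Proposition \ref{prop:spread} with $\ell=\lfloor tN\rfloor-\lfloor t'N\rfloor$ and $w=b\eta N^{2/3}$. Here $\kappa=w^2/\ell^{4/3}$ is of order $q^{2/3}$, and $\kappa\ell^{1/3}$ is of order $N^{1/3}/q$. So, for large $N$, with probability at least $1-Cq^3\exp(-cq^{2/3})$,
\[
\cM_N(\bz(y),t';y^k,t)\geq-C/q\qquad\text{for all }|y|\leq A .
\]
If $\bx$ is strict, let $(\bx',s')=(\bx,0)$. Otherwise let $\bx'=(\eta,2\eta,\dots,k\eta)$ and $s'=q^{-5}$. In that case the first bound of Proposition \ref{prop:spread} gives $\cM_N(0^k,0;\bx',s')\geq-C/q$, with a similar probability.

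On these events, Proposition \ref{prop:tau}(b) and Lemma \ref{lem:strict} give, uniformly for $|y|\leq A$,
\[
\cM_N(\bx,0;y^k,t)\geq\cL(\bx',s';\bz(y),t')-C/q-\op .
\]
Let $N\to\infty$ and then $q\to\infty$, and use the continuity in (L2).
\end{proof}

\subsection{Scaling limit of the stationary model}
We will show that the lower bound is sharp for stationary data, because both sides have the same mean. A related use of stationarity to turn a one-sided bound into an equality appears in \cite{ACH24}.

An \emph{array} is a family of reals $z=(z_i^j)$, $1\leq j\leq k$, $1\leq i\leq k-j+1$, with $z_i^j\leq z_i^{j+1}\leq z_{i+1}^j$. It is strict if all these inequalities are strict. For continuous $f=(f_1,\dots,f_k)$, and with $z^{k+1}$ empty, let
\begin{gather*}
E_f(z)=\sum_{j=1}^k\Big(\sum_if_j(z_i^j)-\sum_if_j(z_i^{j+1})\Big),\qquad F_f(\bx)=\max_{z:\,z^1=\bx}E_f(z),\\
X_f(y)=\sup_\bx\big(F_f(\bx)+\cL(\bx,0;y^k,t)\big).
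\end{gather*}
Adding the same function $f_0$ to every $f_j$ adds $\sum_if_0(z^1_i)$ to $E_f(z)$. Let $B_1,\dots,B_k$ be independent two-sided Brownian motions of variance $2$, independent of $\cL$. The following lemma is proven in Appendix \ref{app}.

\begin{lemma}\label{lem:meanzero}
The function $X_B$ is almost surely finite and continuous. For each $y$, the variable $X_B(y)$ is integrable and $\EE X_B(y)\geq0$.
\end{lemma}

Consider the boundary data of Theorem \ref{thm:stat} for the $k$-polymer, with $\bu=0$, on the quadrant with corner $(-L,0)$. We normalize them by $T(1,0)=\id$. Thus the matrices $T_n=T(n,0)$ satisfy $T_{n-1}=V_nT_n$, with independent $V_n\sim\Bart(\vt,\dots,\vt)$.

The processes $\chi_j(n)=2\log(T_n)_{jj}$ are independent random walks, whose steps have mean $-\psi(\vt)$ and variance $\psi'(\vt)=2a^2/b$. We construct the boundary data for all $N$, together with $B$, independently of $\cL$ and of the linear models. By the theorems of Donsker and Skorokhod, we may do so in such a way that
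\begin{equation}\label{eq:donsker}
\frac{\chi_j([x]_0)+\psi(\vt)([x]_0-1)}{aN^{1/3}}\to B_j(x)\quad\text{almost surely, locally uniformly in }x.
\end{equation}

On the boundary, let $Y(\p)$ be $T(\p)$ followed by a fixed isometry $\RR^k\to H_\p$. Run \eqref{eq:linear}, put $Z^{\mathrm{st}}=Y^\top Y$, and define
\[
X_N(y)=\frac{\log\det Z^{\mathrm{st}}([y]_t,\lfloor tN\rfloor)+k\psi(\vt)\big([y]_t-1+\lfloor tN\rfloor\big)}{aN^{1/3}} .
\]
By Lemma \ref{lem:gram} and Theorem \ref{thm:stat}, $\EE X_N(y)=0$, and $X_N(\cdot)-X_N(0)$ is a diffusively rescaled centered random walk.

Let $\phi_N=\langle(Y(n,0))_{n>-L}\rangle$. Each boundary value enters \eqref{eq:linear} through its own Haar matrix. Apply Lemma \ref{lem:anti} to the sum of all the boundary spaces, and keep a single term on the right of \eqref{eq:anti}. For every tuple $\bx$ on row $0$, this gives
\begin{equation}\label{eq:dom}
\det Z^{\mathrm{st}}(n,m)\gtrsim\|P_\bx\phi_N\|^2\,\tau(\bx,0;n^k,m).
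\end{equation}

\begin{lemma}\label{lem:initial}
For every strict array $z$ with $z^1=\bx$,
\[
\frac{\log\|P_{[\bx]_0}\phi_N\|^2+\psi(\vt)\sum_i([x_i]_0-1)}{aN^{1/3}}\geq E_B(z)-\op .
\]
\end{lemma}

\begin{proof}
Let $n_i^j=[z_i^j]_0$, which is a strict array for large $N$, and let $n_*=n_k^1$. Let $\Delta$ be the determinant whose $i$-th row is the first row of $T_{n_i^1}$. It is one of the coordinates of $P_{[\bx]_0}\phi_N$ in an orthonormal basis, so it suffices to bound $\Delta^2$ from below.

Consider the directed graph with an edge $(n-1,j)\to(n,j')$ of weight $(V_n)_{jj'}$ whenever $j\leq j'$. We call $j$ the level of $(n,j)$. We have $T_n=V_{n+1}\cdots V_{n_*}T_{n_*}$. By the Lindstr\"om--Gessel--Viennot lemma, $\Delta/\det T_{n_*}$ is the signed total weight of the families of vertex-disjoint paths from the points $(n_i^1,1)$ to the points $(n_*,1),\dots,(n_*,k)$. Every such family climbs $\binom k2$ levels in total.

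Mark the $\binom k2$ edges $(n_i^{j+1}-1,j)\to(n_i^{j+1},j+1)$. Their weights are independent $\mathcal N(0,\frac12)$ variables, and $\Delta$ is affine in each of them. A family that uses all marked edges uses no other climbing edge. By disjointness, each of its paths takes a marked edge as soon as it reaches the tail of one. So there is exactly one such family, in which path $i$ enters level $j$ at time $n_i^j$. The coefficient $\Delta_0$ in $\Delta$ of the product of the marked weights therefore satisfies
\[
\log\Delta_0^2=\sum_{j=1}^k\Big(\sum_i\chi_j(n_i^j)-\sum_i\chi_j(n_i^{j+1}-1)\Big).
\]
If $\zeta\sim\mathcal N(0,\frac12)$, then $\PP(|\alpha\zeta+\beta|<\ep|\alpha|)\leq2\ep$ for all real $\alpha,\beta$. Applying this once for each marked edge gives $\Delta^2\gtrsim\Delta_0^2$. We conclude by \eqref{eq:donsker}.
\end{proof}

\begin{proposition}\label{prop:statlimit}
We have $\sup_{|y|\leq A}|X_N(y)-X_B(y)|=\op$.
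\end{proposition}

\begin{proof}
Fix $y$. By \eqref{eq:dom}, Lemma \ref{lem:initial} and Proposition \ref{prop:lower}, every strict rational array $z$ satisfies
\[
X_N(y)\geq E_B(z)+\cL(z^1,0;y^k,t)-\op .
\]
Such arrays are dense among all arrays, so $X_N(y)\geq X_B(y)-\op$ by continuity.

Now take $\bx=1^k$ in \eqref{eq:dom}, for which $\|P_\bx\phi_N\|=1$. By Proposition \ref{prop:tau}(e) and Theorem \ref{thm:lln}, the negative parts of $X_N(y)$ are uniformly integrable. Thus $\EE(X_B(y)-X_N(y))_+\to0$. Since $\EE X_N(y)=0\leq\EE X_B(y)$, we obtain
\[
\EE|X_N(y)-X_B(y)|\leq2\,\EE\big(X_B(y)-X_N(y)\big)_+\to0 .
\]
The convergence in probability is uniform on $[-A,A]$, because $X_B$ is continuous and the random walks $X_N(\cdot)-X_N(0)$ are asymptotically equicontinuous in probability.
\end{proof}

\subsection{Proof of Theorem \ref{thm:airy}}
By Proposition \ref{prop:lower}, only the upper bound in \eqref{eq:goal} remains. Let
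\[
D_N=\sup_{|y|\leq A}\big(\cM_N(0^k,0;y^k,t)-\cL(0^k,0;y^k,t)\big),\qquad D(f)=\sup_{|y|\leq A}\big(X_f(y)-\cL(0^k,0;y^k,t)\big).
\]
Relation \eqref{eq:dom} with $\bx=1^k$ and Proposition \ref{prop:statlimit} give
\begin{equation}\label{eq:DN}
D_N\leq D(B)+\op .
\end{equation}
The pair $(D_N,\cL)$ is independent of $B$. We exploit this by restricting to samples of $B$ that are sharply peaked at the origin.

Let $B_j^\nu(x)=B_j(x)-\nu\min(|x|,1)$, so that $F_{B^\nu}(\bx)=F_B(\bx)-\nu\sum_i\min(|x_i|,1)$. For $|y|\leq A$, the quantity
\[
F_B(\bx)+\cL(\bx,0;y^k,t)-\cL(0^k,0;y^k,t)
\]
is bounded above by $D(B)<\infty$, and tends to zero uniformly in $y$ as $\bx\to0^k$. Hence $D(B^\nu)\to0$ almost surely as $\nu\to\infty$. By the Cameron--Martin theorem, the laws of $B^\nu$ and $B$ are equivalent. So, for every $\ep>0$, the conditional probability $\varrho=\PP(D(B)<\ep\mid\cL)$ is almost surely positive. By independence and \eqref{eq:DN},
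\[
\EE\big[\varrho\,\mathbf 1_{D_N>2\ep}\big]=\PP\big(D_N>2\ep,\ D(B)<\ep\big)\to0 .
\]
As $\varrho>0$ does not depend on $N$, this forces $\PP(D_N>2\ep)\to0$. \qed

\section{Law of large numbers on a strip}\label{sec:strip}

\begin{proof}[Proof of Theorem \ref{thm:strip}]
Let $(O_m)_{m\geq0}$ be Haar distributed $d\times d$ orthogonal matrices, independent of each other and of the model. Set
\[
G_m=O_mZ(m,m)^{1/2},\qquad\zeta_m=\big((G_m^{-1})^\top Z(m+i,m)G_m^{-1}\big)_{1\leq i\leq N}.
\]
Given $Z$, the matrix $G_m$ is uniform among the solutions of $G^\top G=Z(m,m)$. The transition kernel from one row to the next commutes with congruences. Hence the conditional law of $(G_{m+1}G_m^{-1},\zeta_{m+1})$ given the past depends only on $\zeta_m$. In particular $(\zeta_m)$ is a Markov chain on $\pd^N$, and we call its kernel $\mathsf K$. The row-to-row kernel has a positive and jointly continuous density. So, for $\zeta$ in any compact set, the measures $\mathsf K(\zeta,\cdot)$ dominate a common nonzero measure.

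Each vertex of row $N$ can be reached within the strip from each vertex $(i,1)$, $1\leq i\leq N$. Let $S=\sum_{i=1}^NZ(i,0)$. Iterating \eqref{eq:loewner}, we find that every partition function on row $N$ lies between $\omega_-S$ and $\omega_+S$, where $\omega_\pm>0$ depend only on the weights and have integrable logarithms. Whatever the initial state, the eigenvalues of all components of $\zeta_N$ thus lie in $[\omega_-/\omega_+,\omega_+/\omega_-]$.

It follows that $\mathsf K^{N+1}$ satisfies Doeblin's condition. The chain has a unique invariant probability $\varpi$, under which $\log\det\zeta^{(1)}$ is integrable, and the ergodic theorem holds from every initial law. Since
\[
\log\det Z(m+1,m+1)-\log\det Z(m,m)=\log\det W(m+1,m+1)+\log\det\zeta_m^{(1)},
\]
the limit exists and equals $-\psi_d(\theta+u)+\int\log\det\zeta^{(1)}\,d\varpi$.

Now let $v=-u$. By \cite[Theorem 1.19]{BO25}, the walk $Z(i,0)=W_i\star Z(i-1,0)$, with independent $W_i\sim\Wisv(\theta-u)$ and $Z(0,0)\sim\mu$, is stationary. In the variables $(G_0,\zeta_0)$, this measure is $\mathrm{Haar}_{\mathrm{GL}_d}\otimes\varpi_0$, where $\varpi_0$ is the law of the walk started from $\id$. By left invariance of the Haar measure, one step maps it to $\mathrm{Haar}_{\mathrm{GL}_d}\otimes\varpi_0\mathsf K$. Thus $\varpi_0\mathsf K=\varpi_0$, so $\varpi=\varpi_0$ and the integral equals $-\psi_d(\theta-u)$.
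\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:meanzero}}\label{app}

\noindent\textbf{Step 1: A last passage identity.}
With $\cA$ as in \eqref{eq:airy}, we have
\begin{equation}\label{eq:lpp}
\cL(0^k,0;\bx,1)=F_{\cA}(\bx).
\end{equation}
This is part of the description of the extended Airy sheet in \cite{DZ21}, and we recall the argument. In Brownian last passage percolation, the RSK isometry \cite[Proposition 4.1]{DOV22} allows one to replace the environment by its melon $w_1\geq w_2\geq\cdots$. Here $w_j(0)=0$, and $w_1(x)+\dots+w_j(x)$ is the $j$-path passage value from $0^j$ to $x^j$.

A path in the melon from time $0$ to $(x,1)$ has length $w_1(x)$ minus the gaps $w_j-w_{j+1}$ at its jump times. Replacing the $i$-th path $\pi_i$ of a disjoint family by $\min(\pi_i,i)$ therefore does not decrease its length, and it preserves disjointness. Families of this form correspond, through their endpoints and jump times, to arrays $z$, and their total length is $E_w(z)$. This proves the analogue of \eqref{eq:lpp} before the limit, and (L2) gives \eqref{eq:lpp}.

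\medskip\noindent\textbf{Step 2: Starting from the distant past.}
For $S\geq1$, define $f^S$ by
\[
f_1^S(x)+\dots+f_j^S(x)=\cL(0^j,-S;x^j,0)-\cL(0^j,-S;0^j,0),\qquad j\leq k .
\]
It is independent of $\cL$ on the time interval $[0,t]$, and has the law of the rescaled ensemble in (L5). Cutting paths at time $0$ and using \eqref{eq:lpp}, we get
\[
\cL(0^k,-S;y^k,t)-\cL(0^k,-S;0^k,0)\leq X_{f^S}(y).
\]
The left-hand side has mean
\[
\big((S+t)^{1/3}-S^{1/3}\big)\sum_{j\leq k}\EE\cA_j(0)-\frac{ky^2}{S+t},
\]
which tends to zero. Hence $\liminf_{S\to\infty}\EE X_{f^S}(y)\geq0$.

\medskip\noindent\textbf{Step 3: Passing to the limit.}
Put $f^\infty=B$. By (L5) and Kolmogorov's criterion, $f^S\to B$ in law, locally uniformly. For the same reason, the oscillation of $f_j^S(x)+x^2/S$ on $[i,i+1]$ is bounded in every $L^p$, uniformly in $i\in\ZZ$ and $1\leq S\leq\infty$. Summing these oscillations against $(1+|i|)^{-3/2}$, we obtain random variables $\xi_S$, bounded in every $L^p$, such that
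\[
|f_j^S(x)|\leq\xi_S(1+|x|)^{3/2}+x^2/S\qquad\text{for all }x\in\RR,\ j\leq k .
\]
The sum $E_f(z)$ has $k^2$ terms, and $\cL(\bx,0;y^k,t)\leq\sum_i\cL(x_i,0;y,t)$. By (L1), for $\max(1,4k^2t)\leq S\leq\infty$ and $y$ in a bounded interval,
\[
F_{f^S}(\bx)+\cL(\bx,0;y^k,t)\leq\xi'+k^2\xi_S(1+\|\bx\|)^{3/2}-\frac{\|\bx\|^2}{4t},
\]
where $\xi'$ has all moments. At $\bx=0^k$, the left-hand side equals the integrable variable $\cL(0^k,0;y^k,t)$.

Consequently the variables $X_{f^S}(y)$ are uniformly integrable. Moreover, the supremum defining them can be restricted to a ball whose radius is tight in $S$, locally uniformly in $y$. Taking $S=\infty$ shows that $X_B$ is finite and continuous. It also follows that $X_{f^S}(y)\to X_B(y)$ in law and that the means converge. By Step 2, $\EE X_B(y)\geq0$. \qed

\end{document}
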